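\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Small zeros of additive forms and of systems of additive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $R$ additive forms of odd degree $k$ in $s$ variables, with integer coefficients of size at most $A$. We prove that when $s\geq C(k)R$ they have a nontrivial common integer zero of size $O_{k,s}(A^{C(k)R/s})$. No hypothesis is placed on the coefficients, and the exponent is best possible apart from the value of $C(k)$. Schmidt showed in 1979 that the exponent for one form tends to zero with $1/s$, but its order of magnitude was not known. For even $k$, where one must allow a choice of sign in front of each variable, we obtain the same result up to a factor of $\log s$. We also give an analogue of Dirichlet's theorem for additive forms with real coefficients.
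\end{abstract}

\section{Introduction}

\subsection{Results}

This paper gives a sharp quantitative form of the following theorem of Schmidt.

\begin{theorem}[Schmidt \cite{SchmidtII}]\label{thm:schmidt}
Let $k\geq2$ and $\epsilon>0$, and let $s$ be sufficiently large in terms of $k$ and $\epsilon$. If $A\geq 1$ and $a_1,\dots,a_s$ are integers of absolute value at most $A$, then
\[
\sigma_1a_1x_1^k+\dots+\sigma_sa_sx_s^k=0
\]
for some signs $\sigma_i=\pm1$ and some integers $0\leq x_i\leq A^\epsilon$, not all zero.
\end{theorem}

If $k$ is odd the signs can be absorbed into the variables, and one has a small zero of the form $\sum a_ix_i^k$ itself.

The question is how quickly $\epsilon$ may decrease as $s$ grows. For $R$ linear equations, Siegel's lemma supplies the exponent $R/(s-R)$. We show that in every odd degree the exponent has this same order of magnitude. Throughout the paper we write
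\[
\ell=1\quad\text{if $k$ is odd},\qquad \ell=\log 2s\quad\text{if $k$ is even}.
\]

\begin{theorem}\label{thm:main}
For each $k\geq 2$ there is $C=C(k)$ with the following property. Let $s\geq C\ell R$ and $A\geq1$, and let $a_{ji}$ be integers with $|a_{ji}|\leq A$. Then the system
\begin{equation}\label{eq:system}
\sigma_1a_{j1}x_1^k+\dots+\sigma_sa_{js}x_s^k=0\qquad(1\leq j\leq R)
\end{equation}
has a solution in signs $\sigma_i=\pm1$ and integers $x_i$, not all zero, with
\[
0\leq x_i\ll_{k,s}A^{C\ell R/s}.
\]
\end{theorem}

In particular, any $R$ additive forms of odd degree $k$ in $C(k)R$ variables have a nontrivial common integer zero. For real coefficients we have the following.

\begin{theorem}\label{thm:real}
For each $k\geq2$ there is $C=C(k)$ with the following property. Let $s\geq C\ell R$, let $\alpha_{ji}\in[-1,1]$, and let $P$ be sufficiently large in terms of $k$ and $s$. Then there are signs $\sigma_i$ and integers $0\leq x_i\leq P$, not all zero, such that
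\begin{equation}\label{eq:ineq}
|\sigma_1\alpha_{j1}x_1^k+\dots+\sigma_s\alpha_{js}x_s^k|\leq P^{-s/(C\ell R)}\qquad(1\leq j\leq R).
\end{equation}
\end{theorem}

The next lemma, which is proved at the end of \S\ref{sec:proofs}, shows that for odd $k$ both exponents have the correct order. For even $k$ we miss the lower bound by a factor of $\log s$, which enters only in Lemma~\ref{lem:series}.

\begin{lemma}\label{lem:examples}
Let $s>R\geq 1$. For arbitrarily large $A$ there is a system \eqref{eq:system} all of whose nontrivial solutions have $\max x_i\geq A^{R/s}$. For each $P\geq2$ there are $\alpha_{ji}\in[-1,1]$ such that, for all admissible $\sigma_i$ and $x_i$, the left side of \eqref{eq:ineq} is $\gg_s P^{-ks/R}$ for some $j$.
\end{lemma}

Both theorems follow from a more general result, which is a version of Minkowski's theorem for $k$th powers. The determinant of a subgroup of $\Z^s$ is its covolume in its real span.

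\begin{theorem}\label{thm:lattice}
For each $k\geq2$ there is $C=C(k)$ with the following property. Let $L\subset\Z^s$ be a subgroup of rank $s-R$ and determinant $D$, where $R\geq0$ and $s\geq C\ell R$. Then $L$ contains a nonzero vector $(\sigma_1x_1^k,\dots,\sigma_sx_s^k)$ with $\sigma_i=\pm1$ and integers
\[
0\leq x_i\ll_{k,s}D^{C\ell/s}.
\]
\end{theorem}

The case $R=0$ covers arbitrary systems of additive congruences.

\subsection{Related work}\label{sec:related}

Pitman \cite{Pitman} used the circle method to bound the least solution of an additive equation by a power of the coefficients. Birch \cite{Birch} reached the exponent $1/k+\epsilon$ for odd $k$ and large $s$. Schmidt \cite{SchmidtI} obtained this exponent for every $k$, without signs, when there are many coefficients of each sign. He observed that $1/k$ cannot then be lowered. Theorem~\ref{thm:schmidt} is the sequel to that work. Real coefficients were treated by Schlickewei \cite{Schlickewei}, and these results underlie Schmidt's theorem on inequalities for general forms of odd degree \cite{SchmidtIneq}. Baker's book \cite{Baker} gives an account of the subject.

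Br\"udern and Dietmann \cite{BD} obtain an exponent of order $1/s$ for almost all soluble additive equations. For odd $k$, Theorem~\ref{thm:main} shows that the worst equation differs from a typical one only by a constant factor in the exponent.

For $R$ forms of a fixed odd degree, Davenport and Lewis \cite{DL} proved that $O(R^2\log 2R)$ variables guarantee a nontrivial integer zero. Low, Pitman and Wolff \cite{LPW} reduced the number required in the underlying $p$-adic problem to $O(R\log 2R)$.

There is a link with the van der Corput property. Suppose that a nonnegative cosine polynomial $T(\theta)=c_0+\sum_{x\leq P}c_x\cos 2\pi x^k\theta$ has $T(0)=1$ and $c_0\ll P^{-c}$. Integrating $\prod T(\theta_i)$ over the annihilator of $L$ then gives Theorem~\ref{thm:lattice} for that $k$. Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} have recently constructed such polynomials for cubes, so the case $k=3$ can also be deduced from their work. For squares, Fan and Lott \cite{FL} show that none exists. Our proof needs positivity only at fractions of bounded denominator, and only for odd $k$. We get it by averaging over dilations, as do Kamae and Mend\`es France \cite{KMF}, and by using the fact that Gauss sums of odd degree are real, as in \cite{FLMMR,NS}.

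We use three other known ideas. Bentkus and G\"otze \cite{BG} bounded the measure of the set where an exponential sum is large by showing that its points repel one another. M\"uller \cite{Muller} and Rydin Myerson \cite{RM} showed that this leads to a linear dependence on the number of forms. Our Lemma~\ref{lem:repulsion} is a repulsion statement of a different kind which serves the same purpose. The extremal choice in \S\ref{sec:frames} is a relative of the $p$-normalisation of Davenport and Lewis \cite{DL}, carried out at all places at once. Lastly, Lemma~\ref{lem:series} uses Karger's contraction argument in the form given for linear codes by Khanna, Putterman and Sudan \cite{KPS}.

\subsection{Notation}

We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The letter $\eta$ denotes a number in $(0,1)$, which will finally be chosen in terms of $k$ and $s$. Implicit constants may depend on $k$, $s$ and $\eta$, and any other dependence is shown by a subscript. They never depend on $L$. The parameter $P$ is large, and we set
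\[
Z=P^{1/16}.
\]

If $I\subset\{1,\dots,s\}$ we regard $\Z^I$ as a subgroup of $\Z^s$. For a subgroup $\Gamma\subset\Z^I$ we put
\[
\Gamma^\perp=\{\theta\in(\R/\Z)^I: y\cdot\theta=0\text{ for all }y\in\Gamma\},
\]
and we write $\lambda$ for the Haar probability measure on this group. Thus the integral of $e(y\cdot\theta)$ over $\Gamma^\perp$ is $1$ if $y\in\Gamma$ and is $0$ for all other $y\in\Z^I$. Covering a box by smaller boxes and translating shows that, for any $\delta_i>0$ and $c>0$,
\begin{equation}\label{eq:doubling}
\lambda\{\theta\in\Gamma^\perp:\|\theta_i\|\leq c\delta_i\ (i\in I)\}\asymp_c\lambda\{\theta\in\Gamma^\perp:\|\theta_i\|\leq\delta_i\ (i\in I)\}.
\end{equation}

\subsection{Structure of this paper}

In \S\ref{sec:circle} we use the circle method to find a vector of signed $k$th powers in any subgroup which satisfies three hypotheses. In \S\ref{sec:subgroup} we show that after discarding some variables and rescaling the others, every $L$ contains such a subgroup. The theorems are deduced in \S\ref{sec:proofs}.

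\section{The circle method}\label{sec:circle}

Suppose we are given a nonempty set $I\subset\{1,\dots,s\}$, real numbers $X_i\in[Z^4,P]$ for $i\in I$, and a subgroup $\Lambda\subset\Z^I$. Put
\[
H_i=X_i^k,\qquad \T=\Lambda^\perp,\qquad \mu=\lambda\{\theta\in\T:\|\theta_i\|\leq1/H_i\ (i\in I)\}.
\]
Note that $H_i\geq Z^8$. The number $\mu$ will be the size of our main term.

\begin{definition}\label{def:height}
For $\vartheta\in\R/\Z$ and $i\in I$, let
\[
h_i(\vartheta)=\min\Big\{Z,\ \min_{q\geq1}\max\{q,H_i\|q\vartheta\|\}\Big\}.
\]
If $h_i(\vartheta)<Z$, there is exactly one reduced fraction $a/q$ modulo $1$ with $q<Z$ and $H_i|q\vartheta-a|<Z$, and its denominator attains the minimum. We denote this fraction by $\vartheta^*$. For $\theta\in\T$ we put $h(\theta)=\prod_{i\in I}h_i(\theta_i)$, and for $t\in[1,Z]^I$ we put
\[
\mathcal A(t)=\{\theta\in\T:h_i(\theta_i)\leq t_i\ (i\in I)\}.
\]
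\end{definition}

Our hypotheses are as follows. First,
\begin{equation}\label{eq:H1}
\Lambda\text{ is generated by vectors $y$ with }|y_i|\ll H_iZ^{-4}\text{ for all }i\in I.
\end{equation}
Second, for all $t\in[1,Z]^I$,
\begin{equation}\label{eq:H2}
\lambda(\mathcal A(t))\ll\mu\prod_{i\in I}t_i^{100k\sqrt\eta}.
\end{equation}
Third, for all primes $p\leq Z$ and all $B\subset I$,
\begin{equation}\label{eq:H3}
\#\{\theta\in\T:p\theta=0,\ \theta_i=0\text{ for }i\notin B\}\leq p^{\eta|B|}.
\end{equation}
The object of this section is the following result, proved in \S\ref{sec:circleproof}.

\begin{proposition}\label{prop:circle}
There is $c(k)>0$ with the following property. Suppose that $\eta\leq c(k)/\ell$ and that \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:H3} hold. If $P$ is sufficiently large in terms of $k$, $s$, $\eta$ and the implicit constants, then $\Lambda$ contains a vector $(\sigma_ix_i^k)_{i\in I}$ with $\sigma_i=\pm1$ and integers $1\leq x_i\leq X_i$.
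\end{proposition}

The important feature of \eqref{eq:H2} is that the exponent does not involve the dimension of $\T$, which is the number of equations. Each Weyl sum saves a fixed power of $h_i$, and this will be enough however many equations there are.

\subsection{Consequences of the hypotheses}

\begin{lemma}\label{lem:mean}
If \eqref{eq:H2} holds and $\beta>100k\sqrt\eta$, then $\int_\T h^{-\beta}\,d\lambda\ll_\beta\mu$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ consist of $Z$ and the powers of $2$ in $[1,Z]$. Each $\theta\in\T$ satisfies $t_i/2\leq h_i(\theta_i)\leq t_i$ for some $t\in\mathcal D^I$. So the integral is
\[
\ll\mu\sum_{t\in\mathcal D^I}\prod_{i\in I}t_i^{100k\sqrt\eta-\beta}\ll_\beta\mu.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rational}
If \eqref{eq:H1} holds, $\theta\in\T$ and $h(\theta)<Z$, then the point $\theta^*=(\theta_i^*)_{i\in I}$ lies in $\T$.
\end{lemma}

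\begin{proof}
Let $y$ be one of the generators in \eqref{eq:H1}. Then $\|y\cdot\theta^*\|=\|y\cdot(\theta^*-\theta)\|\ll Z^{-3}$. But $y\cdot\theta^*$ is a rational number with denominator at most $h(\theta)<Z$, so it is an integer.
\end{proof}

\subsection{The exponential sums}

For a rational number $a/q$ write $g(a/q)=q^{-1}\sum_{x=1}^qe(ax^k/q)$. Let $W$ be a large integer. It will be chosen in terms of $k$, $s$ and $\eta$, and $P$ will be large in terms of $W$.

We define a random positive integer $n$, which is bounded in terms of $W$. If $k$ is even we take $n=1$. If $k$ is odd we put
\[
\gamma_p=\min\{1,kp^{-1/2}\},\qquad\tau_p=\min\{\tfrac34,3\gamma_p\},
\]
and take $n=\prod_{p\leq W}p^{j_p}$, where the $j_p\in\{0,\dots,W\}$ are independent and
\[
\Pr(j_p\geq j)=\tau_p^j\qquad(0\leq j\leq W).
\]
In either case we set $G(a/q)=\E\,g(n^ka/q)$.

\begin{lemma}\label{lem:gauss}
There is $\kappa=\kappa(k)\in(0,2^{-k})$ such that the following hold whenever $(a,q)=1$.
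\begin{enumerate}
\item[(i)] If $k$ is even then $|G(a/q)|\leq q^{-\kappa}$.
\item[(ii)] If $k$ is odd then $G(a/q)\ll q^{-\kappa}$, uniformly in $W$. Moreover $G(a/q)\geq0$ if $q\leq W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g(a/q)\ll q^{-1/k}$ by \cite[Theorem 4.2]{Vaughan}. Also $|g(a/q)|<1$ for $q>1$, since the terms $x=1$ and $x=q$ differ. This gives (i).

Let $k$ be odd. Replacing $x$ by $-x$ shows that $g$ is real. By the Chinese remainder theorem, if $a/q=\sum_pa_p/p^{m_p}$ modulo $1$ then $g(n^ka/q)=\prod_pg(n^ka_p/p^{m_p})$. The factor at $p$ depends only on the power of $p$ in $n$, so
\[
G(a/q)=\prod_pG(a_p/p^{m_p}).
\]
Now let $p\nmid a$ and $uk<m\leq(u+1)k$ with $u\geq0$. The standard evaluation of Gauss sums to prime power moduli \cite[Lemmas 4.3 and 4.4]{Vaughan} gives $|g(a/p^m)|\leq\gamma_pp^{-u}$. Hence $g(p^{jk}a/p^m)$ has absolute value at most $\gamma_pp^{j-u}$ for $j\leq u$, and it equals $1$ for $j>u$. From the definitions we have
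\[
p\tau_p\geq\tfrac32,\qquad 3\gamma_p\leq4\tau_p,\qquad 3(1-\tau_p)\gamma_p\leq\tau_p.
\]
The first of these gives $\sum_{j\leq u}\tau_p^jp^{j-u}\leq3\tau_p^u$. For every prime $p$ the probability that $p^j\mid n$ is at most $\tau_p^j$, and so
\[
|G(a/p^m)|\leq\tau_p^{u+1}+3\gamma_p\tau_p^u\leq5\tau_p^{m/k}.
\]
Since $\tau_p\leq p^{-c}$ for some $c>0$ depending only on $k$, and $5^{\omega(q)}\ll_\epsilon q^\epsilon$, the upper bound follows. If $p^m\leq W$ then $u<W$, and
\[
G(a/p^m)\geq\tau_p^{u+1}-\sum_{j\leq u}(1-\tau_p)\tau_p^j\gamma_pp^{j-u}\geq\tau_p^u\big(\tau_p-3(1-\tau_p)\gamma_p\big)\geq0.\qedhere
\]
\end{proof}

Let $w(t)=2kt^{k-1}(1-t^k)$, and define
\[
f_i(\vartheta)=\E\,\frac n{X_i}\sum_{1\leq x\leq X_i/n}w\Big(\frac{nx}{X_i}\Big)\cos\big(2\pi(nx)^k\vartheta\big),\qquad
\mathcal N=\int_\T\prod_{i\in I}f_i(\theta_i)\,d\lambda.
\]
By orthogonality, Proposition~\ref{prop:circle} will follow if $\mathcal N\neq0$. We also put
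\[
v(\beta)=\int_0^1w(t)e(\beta t^k)\,dt=2\int_0^1(1-u)e(\beta u)\,du,
\]
so that $v(\beta)\ll(1+|\beta|)^{-1}$ and $\operatorname{Re}v(\beta)=(\sin\pi\beta)^2/(\pi\beta)^2$.

\begin{lemma}\label{lem:weyl}
We have
\begin{equation}\label{eq:approx}
f_i(a/q+\beta)=\operatorname{Re}\big(G(a/q)v(H_i\beta)\big)+O_W\big(q(1+H_i|\beta|)Z^{-4}\big).
\end{equation}
If $P$ is large in terms of $W$, then $f_i(\vartheta)\ll h_i(\vartheta)^{-\kappa}$ for all $\vartheta$, with a constant independent of $W$.
\end{lemma}

\begin{proof}
For \eqref{eq:approx}, split $x$ into classes modulo $q$ and compare each sum with an integral. The function $w(t)e(H_i\beta t^k)$ has total variation $O(1+H_i|\beta|)$ on $[0,1]$, and $X_i\geq Z^4$, which gives the stated error.

If $h_i(\vartheta)<Z$, apply \eqref{eq:approx} with $a/q=\vartheta^*$. By Lemma~\ref{lem:gauss} the main term is $\ll(q+qH_i|\beta|)^{-\kappa}\leq h_i(\vartheta)^{-\kappa}$, and the error is $O_W(Z^{-3})$.

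Suppose that $h_i(\vartheta)=Z$. For each value of $n$, Dirichlet's theorem gives coprime $a,q$ with $q\leq H_i/Z$ and $|qn^k\vartheta-a|<Z/H_i$. We must then have $qn^k\geq Z$. Weyl's inequality \cite[Lemma 2.4]{Vaughan} and partial summation give
\[
f_i(\vartheta)\ll_{W,\epsilon}P^\epsilon Z^{-2^{1-k}},
\]
and this is at most $Z^{-\kappa}$ when $\epsilon$ is small and $P$ is large.
\end{proof}

\subsection{The minor arcs}

From now on we assume the hypotheses of Proposition~\ref{prop:circle}, with $c(k)$ so small that $100k\sqrt\eta\leq\kappa/4$. We cut off the major arcs smoothly. Let $\T_W$ be the set of $\omega\in\T$ all of whose coordinates have order at most $W$, and put
\[
\phi_i(\beta)=\max\{0,1-H_i\|\beta\|/W\},\qquad\Phi(\theta)=\sum_{\omega\in\T_W}\prod_{i\in I}\phi_i(\theta_i-\omega_i).
\]
For large $P$ the summands have disjoint supports, so $0\leq\Phi\leq1$.

\begin{lemma}\label{lem:minor}
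We have $\int_\T(1-\Phi(\theta))\prod_i|f_i(\theta_i)|\,d\lambda\ll\mu W^{-\kappa/2}$.
\end{lemma}

\begin{proof}
We claim that $1-\Phi(\theta)\leq\sum_ih_i(\theta_i)/W$. This is trivial if some $h_i(\theta_i)$ exceeds $W$. Otherwise $\theta^*\in\T_W$ by Lemma~\ref{lem:rational}, and the claim follows from $H_i\|\theta_i-\theta_i^*\|\leq h_i(\theta_i)$. Hence $1-\Phi\ll(h/W)^{\kappa/2}$. Now apply Lemma~\ref{lem:weyl}, and then Lemma~\ref{lem:mean} with $\beta=\kappa/2$.
\end{proof}

\subsection{The major arcs}

For $\sigma\in\{\pm1\}^I$ define
\[
\mathfrak S_\sigma=\sum_{\omega\in\T_W}\prod_{i\in I}G(\sigma_i\omega_i),\qquad
\mathfrak I_\sigma=\int_\T\prod_{i\in I}\phi_i(\beta_i)v(\sigma_iH_i\beta_i)\,d\lambda(\beta),
\]
where each $\beta_i$ is represented in $[-\frac12,\frac12)$. The support of $\Phi$ has measure $O_W(\mu)$ by \eqref{eq:doubling}. The main term of \eqref{eq:approx} is the average of $G(\pm a/q)v(\pm H_i\beta)$ over the two signs. Since $\lambda$ is invariant under translation by $\T_W$, it follows that
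\begin{equation}\label{eq:major}
\int_\T\Phi(\theta)\prod_{i\in I}f_i(\theta_i)\,d\lambda=2^{-|I|}\sum_\sigma\mathfrak S_\sigma\mathfrak I_\sigma+O_W(\mu Z^{-4}).
\end{equation}

\begin{lemma}\label{lem:integral}
Each $\mathfrak I_\sigma$ is real and nonnegative, and $\sum_\sigma\mathfrak I_\sigma\gg\mu$ uniformly in $W$.
\end{lemma}

\begin{proof}
On the real line, the functions $\max\{0,1-H_i|\beta|/W\}$ and $v(\pm H_i\beta)$ are Fourier transforms of nonnegative integrable functions. Their product is continuous and is supported in $(-\frac12,\frac12)$. As a function on $\R/\Z$ it therefore has nonnegative, and hence summable, Fourier coefficients. Orthogonality now gives $\mathfrak I_\sigma\geq0$. Further,
\[
2^{-|I|}\sum_\sigma\mathfrak I_\sigma=\int_\T\prod_{i\in I}\phi_i(\beta_i)\operatorname{Re}v(H_i\beta_i)\,d\lambda.
\]
The integrand is nonnegative, and it is $\gg1$ when $\|\beta_i\|\leq1/(2H_i)$ for all $i$. The result follows from \eqref{eq:doubling}.
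\end{proof}

\begin{lemma}\label{lem:series}
If $c(k)$ is sufficiently small then $\operatorname{Re}\mathfrak S_\sigma\geq\frac12$ for every $\sigma$.
\end{lemma}

\begin{proof}
The point $\omega=0$ contributes $1$. If $k$ is odd, all the other terms are nonnegative by Lemma~\ref{lem:gauss}(ii).

Let $k$ be even. For a torsion point $\omega\in\T$, let $Q(\omega)$ be the product of the orders of its coordinates. The $p$-primary components of $\omega$ lie in $\T$, so Lemma~\ref{lem:gauss}(i) gives
\begin{equation}\label{eq:euler}
|\mathfrak S_\sigma-1|\leq\prod_{p\leq W}(1+\Sigma_p)-1,
\end{equation}
where $\Sigma_p$ is the sum of $Q(\omega)^{-\kappa}$ over the nonzero $\omega\in\T$ whose order is a power of $p$.

Let $V=\{\theta\in\T:p\theta=0\}$, regarded as a subspace of $\mathbb F_p^I$. By the weight of a point we mean its number of nonzero coordinates. By \eqref{eq:H3}, a $u$-dimensional subspace of $V$ is supported on at least $u/\eta$ coordinates. In particular, nonzero points of $V$ have weight at least $1/\eta$.

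We claim that for each integer $b\geq1$, at most $(ps)^b$ points of $V$ have weight at most $b/\eta$. This is clear if $\dim V\leq b$. Otherwise, starting from $V$, choose a coordinate uniformly from the support of the current subspace, and pass to the subspace on which this coordinate vanishes. Repeat until the dimension is $b$. A given point of weight at most $b/\eta$ survives with probability at least
\[
\prod_{u=b+1}^{\dim V}\Big(1-\frac bu\Big)=\binom{\dim V}{b}^{-1}\geq s^{-b}.
\]
Exactly $p^b$ points survive, so the claim follows. Taking differences, and putting $b=\lceil2\eta m\rceil$, we see that for $m\geq1/\eta$ each coset of $V$ in $\T$ has at most $(ps)^{3\eta m}$ points of weight $m$.

Suppose that $\omega$ has order $p^j$, and let $m_t$ be the weight of $p^t\omega$ for $0\leq t<j$. Then each $m_t$ is at least $1/\eta$, and $Q(\omega)=p^{m_0+\dots+m_{j-1}}$. Once $p^{t+1}\omega$ is known, $p^t\omega$ lies in a known coset of $V$. Therefore
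\[
\Sigma_p\leq\sum_{j\geq1}\xi_p^j,\qquad\text{where }\xi_p=\sum_{m\geq1/\eta}(ps)^{3\eta m}p^{-\kappa m}.
\]
We have $ps\leq p^{\log_22s}$ and $\eta\leq c(k)/\log2s$. If $c(k)$ is small it follows that $(ps)^{3\eta}\leq p^{\kappa/2}$, and that
\[
\xi_p\leq\frac{p^{-\kappa/(2\eta)}}{1-2^{-\kappa/2}}\leq\frac1{10p^2}.
\]
So $\Sigma_p\leq1/(5p^2)$, and the right side of \eqref{eq:euler} is less than $\frac12$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:circle}}\label{sec:circleproof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
Take real parts in \eqref{eq:major}, and apply Lemmas~\ref{lem:minor}, \ref{lem:integral} and \ref{lem:series}. This gives
\[
\mathcal N\geq\mu\big(c_1-O(W^{-\kappa/2})-O_W(Z^{-4})\big),
\]
where $c_1>0$ does not depend on $W$ or $P$. We have $\mu>0$. Choosing first $W$ and then $P$ sufficiently large, we obtain $\mathcal N>0$.
\end{proof}

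\section{The auxiliary subgroup}\label{sec:subgroup}

We now show how to satisfy the hypotheses of \S\ref{sec:circle}. The following result is proved in \S\ref{sec:subgroupproof}.

\begin{proposition}\label{prop:subgroup}
Let $P$ be sufficiently large in terms of $k$, $s$ and $\eta$. Let $L\subset\Z^s$ be a subgroup of rank $s-R$ and determinant $D$, and suppose that
\begin{equation}\label{eq:size}
\eta s\geq8kR,\qquad D\leq P^{\eta s/16}.
\end{equation}
Then there are a nonempty set $I$, positive integers $m_i$, real numbers $X_i\in[Z^4,P/m_i]$ and a subgroup $\Lambda\subset\Z^I$ such that \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:H3} hold, and such that $(m_i^ky_i)_{i\in I}\in L$ for every $y\in\Lambda$.
\end{proposition}

\subsection{Counting lattice points}

Let $\Gamma$ be a discrete subgroup of a Euclidean space of dimension at most $s$, with successive minima $\nu_j$. Write $N_\Gamma(t)$ for the number of its points of norm at most $t$. A standard consequence of Minkowski's second theorem is that
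\begin{equation}\label{eq:minkowski}
N_\Gamma(t)\asymp\prod_j\max\{1,t/\nu_j\}\asymp\max_{\Lambda\subset\Gamma}\frac{t^{\rank\Lambda}}{\det\Lambda}.
\end{equation}
Here $\Lambda$ runs over all subgroups of $\Gamma$, and $\det\{0\}=1$. In particular, changing $t$ by a bounded factor changes $N_\Gamma(t)$ by a bounded factor.

\begin{lemma}\label{lem:duality}
If $\Gamma\subset\Z^I$ is a subgroup and $Y_i\geq1$ for $i\in I$, then
\[
\lambda\{\theta\in\Gamma^\perp:\|\theta_i\|\leq1/Y_i\ (i\in I)\}\asymp\frac{\#\{y\in\Gamma:|y_i|\leq Y_i\ (i\in I)\}}{\prod_iY_i}.
\]
\end{lemma}

\begin{proof}
Put $\delta_i=1/(4Y_i)$. By \eqref{eq:doubling}, the left side is comparable to
\[
\int_{\Gamma^\perp}\prod_i\max\{0,1-\|\theta_i\|/\delta_i\}\,d\lambda=\sum_{y\in\Gamma}\prod_i\delta_i\Big(\frac{\sin\pi\delta_iy_i}{\pi\delta_iy_i}\Big)^2.
\]
The terms with all $|y_i|\leq Y_i$ give the lower bound. For the upper bound, divide $\R^I$ into boxes with sides $Y_i$. By taking differences, no box holds more points of $\Gamma$ than are counted in the statement. Summing over the boxes completes the proof.
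\end{proof}

\subsection{An extremal frame}\label{sec:frames}

\begin{definition}
A \emph{frame} $\F$ consists of a set $I\subset\{1,\dots,s\}$, possibly empty, together with positive integers $m_i$ and real numbers $X_i\in[Z^4,P/m_i]$ for $i\in I$. We put $K_i=X_i^kZ^{-4}$, so that $K_i\geq Z^4$. We give the group
\[
L(\F)=\{y\in\Z^I:(m_i^ky_i)_{i\in I}\in L\}
\]
the norm $|y|=(\sum_iy_i^2/K_i^2)^{1/2}$. Taking determinants in this norm, we define
\begin{equation}\label{eq:rho}
\rho(\F)=\max_{\Lambda\subset L(\F)}\frac1{\det\Lambda\,\prod_{i\in I}K_i}.
\end{equation}
\end{definition}

By \eqref{eq:minkowski} we have
\begin{equation}\label{eq:rhocount}
\rho(\F)\asymp N_{L(\F)}(1)\prod_{i\in I}K_i^{-1},
\end{equation}
so $\rho(\F)$ measures the density of $L(\F)$ in the box $|y_i|\leq K_i$.

A \emph{refinement} of $\F$ is a frame $\F'$ with index set $I'\subset I$ and with
\[
m_i'=m_in_i,\qquad X_i'=X_i/t_i\qquad(i\in I'),
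\]
where the $n_i$ are integers and $1\leq n_i\leq t_i$. If $I'=I\cap J$ and all $n_i,t_i$ equal $1$, we write $\F'=\F_J$.

\begin{lemma}\label{lem:monotone}
Let $\F'$ be a refinement of $\F$.
\begin{enumerate}
\item[(i)] We have $\rho(\F')\gg\rho(\F)$.
\item[(ii)] Suppose that $I'=I$ and that $t_i=n_i$ for all $i$. If $\Lambda$ attains the maximum in \eqref{eq:rho}, then
\[
\rho(\F')\geq\rho(\F)\cdot\#\{\theta\in\Lambda^\perp:n_i^k\theta_i=0\ (i\in I)\}\geq\rho(\F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), sort the points of $L(\F)$ of norm at most $1$ into classes as follows. For $i\notin I'$, record $y_i$. For $i\in I'$, record $y_i$ modulo $n_i^k$, and also which interval it lies in when $\R$ is cut into intervals of length $n_i^kK_i/t_i^k$. The number of classes is
\[
\ll\prod_{i\in I\setminus I'}K_i\prod_{i\in I'}t_i^k.
\]
The difference of two points in one class has the form $(n_i^ky_i')_{i\in I'}$, where $y'\in L(\F')$ and $|y_i'|\leq K_i/t_i^k=K_i'$. Apply this to the largest class and use \eqref{eq:rhocount}.

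For (ii), let $M$ be the cardinality in the statement. By duality, the image of $\Lambda$ in $\prod_i\Z/n_i^k\Z$ has order $M^{-1}\prod_in_i^k$. This is therefore the index of $\Lambda\cap\prod_in_i^k\Z$ in $\Lambda$. Dividing the $i$th coordinate by $n_i^k$ embeds this intersection isometrically in $L(\F')$. Since $\prod_iK_i'=\prod_iK_in_i^{-k}$, the result follows.
\end{proof}

Let $J$ be a random subset of $\{1,\dots,s\}$ which contains each index independently with probability $\sqrt\eta$. Define
\[
\rho^*(\F)=\exp\big(\E\log\rho(\F_J)\big),\qquad\Psi(\F)=\rho(\F)\rho^*(\F)\prod_{i\in I}(X_iP^{-1/2})^\eta.
\]
There are finitely many choices for $I$ and the $m_i$, and $\Psi$ is continuous in the $X_i$. So $\Psi$ has a maximum.

\emph{For the rest of this section $\F$ is a frame which maximises $\Psi$, and $\Lambda$ is a subgroup which attains the maximum in \eqref{eq:rho}.} We use the notation $H_i$, $\T$, $\mu$ and $\mathcal A(t)$ of \S\ref{sec:circle} for these data, so that $H_i=Z^4K_i$.

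Comparing $\Psi(\F')$ with $\Psi(\F)$ shows that every refinement satisfies
\begin{equation}\label{eq:extremal}
\frac{\rho(\F')}{\rho(\F)}\cdot\frac{\rho^*(\F')}{\rho^*(\F)}\leq\Delta^\eta,\qquad\text{where }\Delta=\prod_{i\in I'}t_i\prod_{i\in I\setminus I'}X_iP^{-1/2}.
\end{equation}
Each $\F'_J$ is a refinement of $\F_J$. So by Lemma~\ref{lem:monotone}(i) both ratios in \eqref{eq:extremal} are $\gg1$, and hence
\begin{equation}\label{eq:separate}
\Delta\gg1,\qquad\rho(\F')\ll\Delta^\eta\rho(\F),\qquad\rho^*(\F')\ll\Delta^\eta\rho^*(\F).
\end{equation}
Taking $\F'=\F_{I\setminus\{i\}}$ shows that $X_i\gg P^{1/2}=Z^8$. Consequently any choice of $I'$ and of $1\leq n_i\leq t_i\leq Z$ does define a frame.

\begin{lemma}\label{lem:basic}
Assume \eqref{eq:size}. Then $I$ is nonempty, and \eqref{eq:H1} and \eqref{eq:H3} hold. Every $y\in L(\F)$ with $|y|<1$ lies in $\Lambda$. Writing $r=|I|-\rank\Lambda$, we have
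\begin{equation}\label{eq:mu}
\mu\asymp\rho(\F)Z^{-4r}.
\end{equation}
\end{lemma}

\begin{proof}
The empty frame has $\Psi=1$. Let $\F_0$ be the frame which uses all $s$ indices, with $m_i=1$ and $X_i=P$. Using the subgroup $L$ in \eqref{eq:rho} gives $\rho(\F_0)\geq D^{-1}P^{-kR}$, and Lemma~\ref{lem:monotone}(i) gives $\rho^*(\F_0)\gg\rho(\F_0)$. By \eqref{eq:size} we have $\Psi(\F_0)\gg P^{\eta s/8}$. So $\Psi(\F_0)>1$, and $I$ is nonempty.

If $y\in L(\F)\setminus\Lambda$ and $|y|<1$, then $\Lambda+\Z y$ has smaller determinant than $\Lambda$, which is impossible. Next, no subgroup of $\Lambda$ has smaller determinant than $\Lambda$. By \eqref{eq:minkowski} the successive minima of $\Lambda$ therefore satisfy
\[
\prod_j\max\{1,\nu_j^{-1}\}\asymp(\det\Lambda)^{-1}\asymp\prod_j\nu_j^{-1}.
\]
So they are all $O(1)$. Thus $\Lambda$ has a basis of vectors of norm $O(1)$, which is \eqref{eq:H1}. It also follows that $N_\Lambda(Z^4)\asymp Z^{4\rank\Lambda}/\det\Lambda$, and then Lemma~\ref{lem:duality} gives \eqref{eq:mu}.

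For \eqref{eq:H3}, take $I'=I$, with $n_i=t_i=p$ for $i\in B$ and $n_i=t_i=1$ otherwise. Lemma~\ref{lem:monotone}(ii), applied to each $\F_J$, gives $\rho^*(\F')\geq\rho^*(\F)$. Applied to $\F$, it shows that $\rho(\F')/\rho(\F)$ is at least the left side of \eqref{eq:H3}. Since $\Delta=p^{|B|}$, the result follows from \eqref{eq:extremal}.
\end{proof}

It remains to prove \eqref{eq:H2}. We first treat the points of $\mathcal A(t)$ whose denominators are prescribed.

\begin{lemma}\label{lem:bohr}
Let $t\in[1,Z]^I$ and $I'=\{i\in I:t_i<Z\}$. For integers $q_i$ with $1\leq q_i\leq t_i$, where $i\in I'$, put
\[
\mathcal B(q,t)=\{\theta\in\T:\|q_i\theta_i\|\leq t_i/H_i\ (i\in I')\}.
\]
Then $\lambda(\mathcal B(q,t))\ll\mu\prod_{i\in I}t_i^{16\eta}$.
\end{lemma}

\begin{proof}
Put $B=I\setminus I'$. Let $\F'$ be the refinement given by $I'$, the numbers $t_i$, and $n_i=q_i$. Write $H_i'=H_i/t_i^k$ and
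\[
\Lambda'=\{y\in\Z^{I'}:(q_i^ky_i)_{i\in I'}\in\Lambda\}\subset L(\F').
\]
The homomorphism $\theta\mapsto(q_i^k\theta_i)_{i\in I'}$ maps $\T$ onto $(\Lambda')^\perp$, so it preserves Haar measure. On $\mathcal B(q,t)$ we have $\|q_i^k\theta_i\|\leq1/H_i'$. Define $u$ by $|I'|-\rank\Lambda'=r-u$. By Lemma~\ref{lem:duality}, \eqref{eq:minkowski} and \eqref{eq:rhocount},
\[
\lambda(\mathcal B(q,t))\ll\frac{N_{\Lambda'}(Z^4)}{\prod_{i\in I'}H_i'}\ll\frac{Z^{4\rank\Lambda'}N_{\Lambda'}(1)}{\prod_{i\in I'}H_i'}\ll\rho(\F')Z^{-4(r-u)}.
\]
With \eqref{eq:separate} and \eqref{eq:mu} this gives
\begin{equation}\label{eq:bohr}
\lambda(\mathcal B(q,t))\ll\mu Z^{4u}P^{\eta|B|/2}\prod_{i\in I'}t_i^\eta.
\end{equation}

We now bound $u$. The group $\Lambda'$ has the same rank as $\Lambda\cap\Z^{I'}$, so the projection of $\Lambda$ to $\Z^B$ has rank $|B|-u$. Hence there is $B_0\subset B$, of size $|B|-u$, such that any point of $\Lambda$ which vanishes on $B_0$ vanishes on $B$. Sort the points of $\Lambda$ of norm at most $1$ by their coordinates in $B_0$, and take differences in the largest class. Since $N_\Lambda(1)\gg\rho(\F)\prod_{i\in I}K_i$, we find that
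\[
\rho(\F_{I'})\gg\rho(\F)\prod_{i\in B\setminus B_0}K_i\geq\rho(\F)Z^{4u}.
\]
So \eqref{eq:separate} gives $Z^{4u}\ll P^{\eta|B|/2}$. Insert this in \eqref{eq:bohr}, and note that $P=t_i^{16}$ for $i\in B$.
\end{proof}

\subsection{Repulsion}

Summing Lemma~\ref{lem:bohr} over all $q$ would lose a factor of $\prod t_i$, which is too much. We will show that very few vectors $q$ actually occur, because a small proportion of the coordinates of $\theta$ almost determines all the denominators. This is the reason for including $\rho^*$ in the definition of $\Psi$.

\begin{definition}
Let $J\subset I$. An index $i\in I$ is \emph{tied} to $J$ if there is $y\in L(\F)$, supported on $J\cup\{i\}$, with $|y|<1$ and $y_i\neq0$. We write $J^+$ for the union of $J$ with the set of indices in $I$ which are not tied to $J$.
\end{definition}

\begin{lemma}\label{lem:sample}
For each $t\in[1,Z]^I$ there is $J\subset I$ such that
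\[
\prod_{i\in J^+}t_i\leq\prod_{i\in I}t_i^{4\sqrt\eta}.
\]
\end{lemma}

\begin{proof}
Let $J$ be the random set from \S\ref{sec:frames}, intersected with $I$. Fix $i\in I$, and let $\pi_i$ be the probability that $i$ is not tied to $J$. This event depends only on $J\setminus\{i\}$. So with probability $\pi_i\sqrt\eta$, the index $i$ lies in $J$ and is not tied to $J$. In that case $L(\F_J)$ and $L(\F_{J\setminus\{i\}})$ have the same points of norm at most $\frac12$, and therefore
\[
\rho(\F_{J\setminus\{i\}})\gg K_i\rho(\F_J)\geq P^{1/4}\rho(\F_J).
\]
In all other cases we have $\rho(\F_{J\setminus\{i\}})\gg\rho(\F_J)$, by Lemma~\ref{lem:monotone}(i). Take logarithms, average over $J$, and use \eqref{eq:separate}. We obtain
\[
\tfrac14\pi_i\sqrt\eta\log P-O(1)\leq\log\frac{\rho^*(\F_{I\setminus\{i\}})}{\rho^*(\F)}\leq\tfrac12\eta\log P+O(1).
\]
Thus $\pi_i\leq3\sqrt\eta$ for large $P$, and each $i$ lies in $J^+$ with probability at most $4\sqrt\eta$. The lemma follows on taking the expectation of $\sum_{i\in J^+}\log t_i$.
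\end{proof}

\begin{lemma}\label{lem:repulsion}
For each $J\subset I$ there are integers $1\leq b_i\leq K_i$, for $i\in I$, with the following property. Suppose that $\theta,\psi\in\T$ satisfy $\|\theta_j-\psi_j\|\leq1/H_j$ for all $j\in J^+$. If $h_i(\theta_i)<Z$ and $h_i(\psi_i)<Z$, then
\[
b_i\theta_i^*=b_i\psi_i^*\quad\text{in }\R/\Z.
\]
\end{lemma}

\begin{proof}
If $i\in J^+$ take $b_i=1$. Otherwise let $y$ be a vector which ties $i$ to $J$, and take $b_i=|y_i|$. By Lemma~\ref{lem:basic} we have $y\in\Lambda$, so $y\cdot(\theta-\psi)=0$. Moreover $|y_j|\leq K_j=H_jZ^{-4}$ for each $j$. In either case it follows that $\|b_i(\theta_i-\psi_i)\|\leq sZ^{-4}$. Since $\theta_i^*$ and $\psi_i^*$ are within $Z/H_i$ of $\theta_i$ and $\psi_i$, we have
\[
\|b_i(\theta_i^*-\psi_i^*)\|\leq sZ^{-4}+2Z^{-3}<Z^{-2}.
\]
The number $b_i(\theta_i^*-\psi_i^*)$ is rational with denominator less than $Z^2$, so it is an integer.
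\end{proof}

\subsection{The proof of Proposition \ref{prop:subgroup}}\label{sec:subgroupproof}

\begin{proof}[Proof of Proposition \ref{prop:subgroup}]
In view of Lemma~\ref{lem:basic} we need only prove \eqref{eq:H2}. Fix $t\in[1,Z]^I$, and put $Q=\prod_{i\in I}t_i$ and $I'=\{i\in I:t_i<Z\}$. For $\theta\in\mathcal A(t)$ and $i\in I'$, let $q_i(\theta)$ be the denominator of $\theta_i^*$. Let $\mathcal Q$ be the set of all vectors $q(\theta)$ which arise in this way. Since $\theta\in\mathcal B(q(\theta),t)$, Lemma~\ref{lem:bohr} gives
\begin{equation}\label{eq:union}
\lambda(\mathcal A(t))\ll\mu Q^{16\eta}\,\#\mathcal Q.
\end{equation}
We consider two cases.

Suppose first that $Q<Z$, so that $I'=I$. Let $\theta\in\mathcal A(t)$, put $q=q(\theta)$, and let $N$ be the least common multiple of the $q_i$. By Lemma~\ref{lem:rational} the point $\theta^*$ lies in $\T$, and it has order $N$. Translate the set $\{\beta\in\T:\|\beta_i\|\leq1/H_i\ (i\in I)\}$ by the multiples of $\theta^*$. This produces $N$ disjoint sets of measure $\mu$, all contained in $\mathcal B(q,q)$. So Lemma~\ref{lem:bohr} shows that $N\ll Q^{16\eta}$. Each $q_i$ divides $N$, and the divisor bound now gives
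\[
\#\mathcal Q\ll Q^{32\eta}.
\]

Suppose next that $Q\geq Z$. Choose $J$ as in Lemma~\ref{lem:sample}. For each $j$, the set of $\vartheta$ with $h_j(\vartheta)\leq t_j$ can be covered by $O(t_j^{16k})$ arcs of length $1/H_j$. Indeed $O(t_j^2)$ arcs suffice if $t_j<Z$, while if $t_j=Z$ then $H_j\leq P^k=t_j^{16k}$. We may therefore divide $\mathcal A(t)$ into $O(Q^{64k\sqrt\eta})$ classes, in such a way that any two points $\theta,\psi$ of one class satisfy $\|\theta_j-\psi_j\|\leq1/H_j$ for all $j\in J^+$. Fix a point $\psi$ in a class. By Lemma~\ref{lem:repulsion}, every $\theta$ in that class satisfies
\[
q_i(\theta)\mid b_iq_i(\psi)\qquad(i\in I').
\]
Here $b_iq_i(\psi)\leq P^k$. By the divisor bound, each class contributes $O(Z^\eta)$ vectors to $\mathcal Q$. As $Z\leq Q$, we conclude that
\[
\#\mathcal Q\ll Q^{64k\sqrt\eta+\eta}.
\]

In both cases \eqref{eq:union} gives $\lambda(\mathcal A(t))\ll\mu Q^{100k\sqrt\eta}$, as required.
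\end{proof}

\section{The proof of Theorems \ref{thm:main}, \ref{thm:real} and \ref{thm:lattice}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $c(k)\leq\frac12$ be as in Proposition~\ref{prop:circle}, and put $\eta=c(k)/\ell$ and $C=8k/c(k)$. Take
\[
P=\max\{P_0,D^{16/(\eta s)}\},
\]
where $P_0$ is large in terms of $k$ and $s$. If $s\geq C\ell R$ then \eqref{eq:size} holds. Apply Proposition~\ref{prop:subgroup} and then Proposition~\ref{prop:circle}. We obtain a vector $(\sigma_i(m_ix_i)^k)_{i\in I}$ in $L$, where $I$ is nonempty and $1\leq m_ix_i\leq P$. Since $D\geq1$ and $16/\eta\leq C\ell$, we have $P\ll D^{C\ell/s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be the group of $y\in\Z^s$ such that $\sum_ia_{ji}y_i=0$ for all $j$. Its rank is at least $s-R$. Its determinant equals that of the lattice of integer points in the row space of $(a_{ji})$, and so is at most $(A\sqrt s)^R$ by Hadamard's inequality. Now apply Theorem~\ref{thm:lattice}.
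\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $C_0$ be the constant in Theorem~\ref{thm:main}. Put $C=4(k+1)C_0$ and $E=s/(2C_0\ell R)$, so that $E\geq2k+2$. Let $A=\lfloor P^E\rfloor$, and let $a_{ji}$ be an integer nearest to $A\alpha_{ji}$. Theorem~\ref{thm:main} gives a nontrivial solution of \eqref{eq:system} with $x_i\ll P^{1/2}$, so that $x_i\leq P$ when $P$ is large. For this solution the left side of \eqref{eq:ineq} is at most
\[
sP^k/A\leq P^{-E/2}\leq P^{-s/(C\ell R)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:examples}]
Divide the variables into $R$ blocks of size at most $m=\lceil s/R\rceil$, noting that $1\leq m-1<s/R$. We use one form for each block, and number the variables of a block from $0$.

Let $p$ be a prime and put $A=p^{m-1}$. If $\sum_i\sigma_ip^ix_i^k=0$, then the first nonzero $x_i$ in the block is divisible by $p$. So every nontrivial solution has $\max x_i\geq p\geq A^{R/s}$.

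For the second claim use the coefficients $(2P^k)^{-i}$. If $x_i$ is the first nonzero variable in a block, the value of the corresponding form has modulus at least
\[
(2P^k)^{-i}\Big(1-\frac{P^k}{2P^k-1}\Big)\geq\tfrac13(2P^k)^{1-m}\gg_sP^{-ks/R}.\qedhere
\]
\end{proof}

\end{document}
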